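\documentclass{amsart}

\usepackage{amssymb}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}
\usepackage{cleveref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\hq}{/\!\!/}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\Top}{Top}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Fr}{Fr}
\DeclareMathOperator{\ps}{ps}
\DeclareMathOperator{\sign}{sign}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator*{\colim}{colim}

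\begin{document}

\title[Special generic maps and the Gromoll filtration]{Special generic maps and the Gromoll filtration of $bP_{4k}$}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
A smooth map is called special generic if definite folds are its only singularities.
Saeki's problem of deciding which Euclidean spaces receive such a map from a given homotopy sphere turns out to be equivalent to the classical problem of computing the Gromoll filtration.
In this paper, we solve both problems, up to an additive error independent of the dimension, for all homotopy spheres of dimension $n=4k-1$ that bound parallelizable manifolds.
Those of odd order come from families of diffeomorphisms of the $6$-disk, and have special generic maps to $\R^{p}$ for all $p\leq n-6$.
If the $r$-fold multiple of the Milnor sphere has even order, then its depth in the filtration lies between $2\nu-3$ and $2\nu+6$, where $\nu$ is the $2$-adic valuation of $r$.
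The main step is the construction of topological $\R^{d}$-bundles over spheres whose Hirzebruch number is a prescribed power of two.
It combines embedding calculus with the homology of congruence subgroups of symplectic groups.
\end{abstract}

\maketitle

\section{Introduction}

A guiding question of global singularity theory is how much of the smooth structure of a manifold is reflected by the singularities of its maps.
When critical points of all indices are allowed, the resulting invariants tend to be coarse.
For instance, Wrazidlo \cite{wra2} showed that the cusp cobordism class of a Morse function on a manifold with boundary is determined by a single invariant of Euler characteristic type.
In contrast, Saeki \cite{sae3} identified the cobordism group of Morse functions having only extrema with the group $\Theta_{n}$ of homotopy spheres.
For higher dimensional targets, the analogues of such functions are the special generic maps.
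In 1993, Saeki \cite[Problem 5.3]{sae2} asked for which $p$ a given manifold, and in particular a given exotic $n$-sphere, has a special generic map to $\R^{p}$.
For exotic spheres of dimension $n \geq 7$, such maps exist when $p=1,2,n$, and do not exist when $p=n-3,n-2,n-1$.
Wrazidlo \cite{wra1} related the intermediate cases to the Gromoll filtration, and settled the problem for the Milnor $7$-sphere.

The Gromoll filtration \cite{gro} dates from 1966.
It records the smallest $d$ for which a homotopy sphere can be assembled from a family of diffeomorphisms of the disk $D^{d}$.
Its two ends are described by the theorems of Cerf \cite{cerf} and Hatcher \cite{hat}.
In between, it has remained unknown even on the cyclic subgroup $bP_{4k}\subset\Theta_{4k-1}$ of spheres that bound parallelizable manifolds.
Antonelli, Burghelea and Kahn \cite{abk} used plumbing pairings to find exotic $n$-spheres for which $d$ is at most about $n/2$, and odd-primary results were obtained by Burghelea and Lashof \cite{bl}.
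Crowley and Schick \cite{cs} and Crowley, Schick and Steimle \cite{css} reached $d=7$ and $d=6$, respectively, for certain elements of order two.
In the opposite direction, Weiss \cite{wei1,wei2} derived obstructions from the signature of a parallelizable filling.

A related line of research starts with Weiss' discovery \cite{wei3} that the rational Pontryagin classes of topological $\R^{d}$-bundles need not vanish above degree $2d$.
Galatius and Randal-Williams \cite{grw3} proved that these classes are algebraically independent for $d\geq4$.
Krannich and Kupers \cite{kk} proved that for $d\geq6$ each of them is non-zero on some bundle over a sphere.
By smoothing theory, such a bundle yields a homotopy sphere that comes from $D^{d}$.
However, as $\Theta_{n}$ is finite, rational results do not tell us which homotopy spheres arise in this way.
\par\medskip

In this paper, we determine the Gromoll filtration on $bP_{4k}$ up to an additive error that does not depend on $k$ (see \Cref{main theorem}).
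This answers Saeki's question for every sphere in $bP_{4k}$ and all but at most nine values of $p$.
Spheres of odd order come from $D^{6}$, and on the $2$-primary part the Gromoll filtration is essentially the $2$-adic filtration.
Our principal contribution is the existence half of this statement, which follows from an integral version of the theorem of Krannich and Kupers (see \Cref{bundle theorem}).
Obstructions of the kind needed for the other half go back to Weiss, and we include an index-theoretic proof of the form we use.

As in \cite{wei3}, our bundles arise from families of self-embeddings of a punctured connected sum of copies of $S^{h}\times S^{h}$.
We show that, after completion at a prime, the homology of arbitrarily deep congruence subgroups of $\Sp_{2g}(\Z)$ is realized by such families.
We then produce classes in this homology from two symplectic representations of a cyclic group that are congruent modulo every integer, but are not isomorphic over $\R$.
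Several ingredients have antecedents.
Forms with cyclic symmetry were used to detect Pontryagin classes in \cite{grw3}, and Mezher \cite{mez} applied profinite completion to embedding calculus.
The argument of \Cref{cyclic groups} is modelled on the use of Volodin spaces in excision for algebraic $K$-theory (compare \cite{sus}), and on the triviality of the action on completed homology \cite{ce}.
In degree two, the existence of classes that come from all congruence subgroups is a theorem of Deligne \cite{del}.

We state our results in \Cref{statement}, and collect background material in \Cref{preliminaries}.
\Cref{congruence subgroups} and \Cref{cyclic groups} contain the two steps of the construction just described, and \Cref{obstruction} contains the obstruction.
These are assembled in \Cref{proof of main theorem}.
The equivalence of Saeki's problem with the computation of the Gromoll filtration is proved in \Cref{special generic maps}.

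Manifolds and maps between them are smooth unless they are called topological.
We write $\Diff_{\partial}(M)$ for the group of diffeomorphisms of $M$ that are the identity near $\partial M$, and $\Top(d)$ for the group of homeomorphisms of $\R^{d}$.
The space $BG$ classifies stable spherical fibrations, and $L_{k}\in H^{4k}(B\Top;\Q)$ is the Hirzebruch class.
Homotopy orbit spaces are denoted by $X\hq\mathcal{G}$.

\section{Statement of main result}\label{statement}

Let $n\geq p\geq1$.
A map $f\colon M^{n}\to\R^{p}$ is \emph{special generic} if near each singular point it has, in suitable charts, the form
$$
(x_{1},\dots,x_{n})\mapsto(x_{1},\dots,x_{p-1},x_{p}^{2}+\dots+x_{n}^{2}).
$$

For $n\geq7$ we have $\Theta_{n}\cong\pi_{0}\Diff_{\partial}(D^{n-1})$.
A family of diffeomorphisms of $D^{n-p}$ that is parametrized by $D^{p-1}$, and trivial near $\partial D^{p-1}$, can be viewed as a single diffeomorphism of $D^{p-1}\times D^{n-p}$.

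\begin{definition}[Gromoll filtration]\label{definition gromoll}
For $1\leq p<n$, let $\Gamma^{n}_{p}$ be the image of the resulting homomorphism $\pi_{p-1}\Diff_{\partial}(D^{n-p})\to\Theta_{n}$.
The \emph{depth} $\gamma(\Sigma)$ of $\Sigma\in\Theta_{n}$ is the largest $p<n$ such that $\Sigma\in\Gamma^{n}_{p}$.
\end{definition}

The groups $\Gamma^{n}_{p}$ decrease with $p$.
We have $\Gamma^{n}_{2}=\Theta_{n}$ by \cite{cerf} and $\Gamma^{n}_{n-3}=0$ by \cite{hat}, so that $2\leq\gamma(\Sigma)\leq n-4$ whenever $\Sigma$ is exotic.

Now let $n=4k-1$ with $k\geq2$.
The group $bP_{4k}$ is generated by the Milnor sphere $\Sigma_{M}$, which bounds a parallelizable manifold of signature $8$.
Its order is
\begin{align}\label{order}
a_{k}\cdot2^{2k-2}\cdot(2^{2k-1}-1)\cdot\operatorname{num}\big(|B_{2k}|/4k\big),
\end{align}
where $a_{k}$ is $1$ for even $k$ and $2$ for odd $k$, $B_{2k}$ is a Bernoulli number, and the last two factors are odd \cite{km}.
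If $\Sigma=r\Sigma_{M}$ has even order, then the $2$-adic valuation of $r$ depends only on $\Sigma$, and we denote it by $\nu(\Sigma)$.

\begin{theorem}\label{main theorem}
Let $n=4k-1\geq7$ and $\Sigma\in bP_{4k}$.
For $1 \leq p<n$, there is a special generic map $\Sigma\to\R^{p}$ if and only if $p\leq\gamma(\Sigma)$.
Moreover:
\begin{enumerate}[(a)]
\item If $\Sigma$ has odd order, then $\gamma(\Sigma)\geq n-6$.
\item If $\Sigma$ has even order, then $2\nu(\Sigma)-3\leq\gamma(\Sigma)\leq2\nu(\Sigma)+6$.
\end{enumerate}
\end{theorem}

Both lower bounds will be deduced from the next result.

\begin{theorem}\label{bundle theorem}
Let $m$ be an odd integer with $1\leq m\leq2k-3$, and put $d=4k-2m$.
There is a topological $\R^{d}$-bundle $\xi$ over $S^{4k}$ which is stably fiber homotopy trivial and satisfies
$$
\langle L_{k}(\xi),[S^{4k}]\rangle=2^{m+3}.
$$
Consequently, $2^{m}\cdot bP_{4k}\subset\Gamma^{4k-1}_{2m-1}$.
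\end{theorem}

\begin{remark}[the $6$-disk]
Taking $m=2k-3$, we see that the image of $\pi_{4k-8}\Diff_{\partial}(D^{6})\to\Theta_{4k-1}$ contains a cyclic group of order $2a_{k}(2^{2k-1}-1)\operatorname{num}(|B_{2k}|/4k)$.
This number grows faster than exponentially in $k$.
For example, at least $124$ of the $992$ homotopy $11$-spheres have special generic maps to $\R^{5}$.
\end{remark}

\begin{remark}[Pontryagin classes]
Let $G/\Top(d)$ be the homotopy fiber of $B\Top(d)\to BG$.
For $d\geq6$ and $k\geq2$, the homomorphism
$$
\pi_{4k}(G/\Top(d))\to\pi_{4k}(G/\Top)\cong\Z
$$
is non-zero by \cite[Theorem A]{kk}.
\Cref{bundle theorem} shows that the order of its cokernel divides $2^{2k-3}$.
Our proof does not use the results of \cite{kk}.
\end{remark}

\begin{remark}[remaining cases]
We do not determine the exact value of $\gamma(\Sigma)$.
In case (a), the undecided target dimensions are $n-5$ and $n-4$, which involve diffeomorphisms of $D^{5}$ and $D^{4}$.
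In particular, our bounds give nothing new for $n=7$.
We prove no bounds for homotopy spheres outside $bP_{4k}$.
\end{remark}

\section{Preliminaries on towers and self-embeddings}\label{preliminaries}

Until the end of \Cref{cyclic groups}, we fix a prime $\ell$, and integers $k$, $m$ and $d$ as in \Cref{bundle theorem}.
Thus $d=2h$, where $h=2k-m\geq3$ is odd.

\subsection{Towers}
A \emph{tower} is a sequence of spaces and maps $\mathbf{A}=(A_{1}\leftarrow A_{2}\leftarrow\cdots)$.
A single space is regarded as a constant tower.
A map of towers is an \emph{$\ell$-equivalence} if it induces an isomorphism on $\colim_{s}H^{*}(-;\F_{\ell})$.
A tower is \emph{acyclic} if its spaces are connected, their groups $H^{i}(-;\F_{\ell})$ are finite, and its map to a point is an $\ell$-equivalence.

\begin{lemma}\label{lemma acyclic}
\begin{enumerate}[(a)]
\item A tower of fibrations over connected spaces whose fibers form an acyclic tower is an $\ell$-equivalence.
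\item If $A$ is a finitely generated abelian group and $i\geq1$, then the tower $K(\ell^{s}A,i)$ is acyclic.
\item If $U_{1}\supset U_{2}\supset\cdots$ is cofinal among the finite index subgroups of a finitely generated nilpotent group, then the tower $BU_{s}$ is acyclic.
\end{enumerate}
\end{lemma}

\begin{proof}
(a).
Take the colimit of the Serre spectral sequences.
In each positive fiber degree, the coefficient system at a given stage maps to zero at some later stage.

(b).
For large $s$, the group $\ell^{s}A$ has no $\ell$-torsion.
The cohomology is then generated by classes of degree $i$ under products and Steenrod operations, and these classes vanish at the next stage.

(c).
Finitely generated nilpotent groups are good in the sense of \cite[I.2.6]{ser}, so every class of positive degree vanishes on a subgroup of finite index.
\end{proof}

Let $Y$ be a connected nilpotent space with finitely generated homotopy groups; we say that $Y$ is nilpotent of finite type.
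Let $Y_{(s)}$ be the $s$-th Postnikov section of the $s$-th stage of its Bousfield--Kan $\F_{\ell}$-tower \cite{bk}.
The tower $Y_{(s)}$ is functorial, and its homotopy limit is the $\ell$-completion $\widehat{Y}$.
Each $Y_{(s)}$ is built from a point by finitely many principal fibrations with fibers $K(\F_{\ell},i)$, $i \geq 1$.
We put
$$
\{\mathbf{A},Y\}=\lim_{s}\,\colim_{r}\,[A_{r},Y_{(s)}].
$$
This set is natural in both variables, and it receives a natural map from $[A_{1},Y]$.

\begin{lemma}\label{lemma completion}
\begin{enumerate}[(a)]
\item An $\ell$-equivalence induces a bijection on $\{-,Y\}$.
\item If $Y$ is simple, and $K$ is a finite complex whose reduced integral homology is a finite $\ell$-group, then $[K,Y]\to\{K,Y\}$ is a bijection.
\end{enumerate}
\end{lemma}

\begin{proof}
(a).
The functor $Z\mapsto\operatorname{hocolim}_{r}\Map(A_{r},Z)$ preserves homotopy pullbacks.
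An $\ell$-equivalence induces an equivalence of its values on $Z=K(\F_{\ell},i)$, and hence on $Z=Y_{(s)}$.

(b).
The homotopy groups of $\Map(K,Y_{(s)})$ are finite, so $\{K,Y\}=[K,\widehat{Y}]$.
Now use induction over the Postnikov tower of $Y$, and the isomorphism $\widetilde{H}^{*}(K;A)\cong\widetilde{H}^{*}(K;A\otimes\Z_{\ell})$ for finitely generated $A$.
\end{proof}

\subsection{Self-embeddings}
Let $W_{g}$ be the connected sum of $g \geq 2$ copies of $S^{h}\times S^{h}$ with an open disk removed.
Fix a $(d-1)$-disk $\partial_{0}\subset\partial W_{g}$, so that $W_{g}$ is obtained from $\partial_{0}\times[0,1]$ by attaching $2g$ handles of index $h$.
Let $\mathcal{E}_{g}$ be the monoid of self-embeddings of $W_{g}$ which fix a neighborhood of $\partial_{0}$, and are isotopic through such embeddings to an element of $\Diff_{\partial}(W_{g})$.
We use the following results.
\begin{itemize}
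\item There is a fiber sequence $B\Diff_{\partial}(D^{d})\to B\Diff_{\partial}(W_{g})\to B\mathcal{E}_{g}$, which extends to the right by a simply connected delooping $B^{2}\Diff_{\partial}(D^{d})$ \cite{wei3}, \cite[Section 4]{kup}.
\item The homotopy groups of $B\Diff_{\partial}(D^{d})$ and of $B\Top(d)$ are finitely generated \cite{kup}.
\item For fixed $i$ and large $g$, the stabilization map $H_{i}(B\Diff_{\partial}(W_{g}))\to H_{i}(B\Diff_{\partial}(W_{g+1}))$ is an isomorphism of finitely generated groups \cite{grw1,grw2}.
\item The action of $\pi_{0}\mathcal{E}_{g}=\pi_{0}\Diff_{\partial}(W_{g})/\Theta_{d+1}$ on $H_{h}(W_{g})$ has an image of finite index in $\Sp_{2g}(\Z)$.
Its kernel is $\Hom(H_{h}(W_{g}),S\pi_{h}SO(h))$, where $S\pi_{h}SO(h)$ is the image of $\pi_{h}SO(h)$ in $\pi_{h}SO(h+1)$ \cite{kre}.
\end{itemize}

\begin{lemma}\label{lemma stability}
For large $g$, the group $H^{2m}(B\mathcal{E}_{g};\Z)$ is finitely generated and independent of $g$.
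\end{lemma}

\begin{proof}
The Serre spectral sequence of $B\mathcal{E}_{g}\to B^{2}\Diff_{\partial}(D^{d})$ shows that the homology of $B\mathcal{E}_{g}$ is finitely generated in degrees $\leq 2m$ when $g$ is large.
Glue a copy of $W_{1}$ to $\partial_{0}$ and extend embeddings by the identity.
This maps the fiber sequence $B\Diff_{\partial}(D^{d})\to B\Diff_{\partial}(W_{g})\to B\mathcal{E}_{g}$ to the one for $g+1$, by an equivalence on fibers.
As the sequences deloop, the coefficients in the relative Serre spectral sequence are constant.
Hence, the lowest non-zero relative homology groups of the base spaces and of the total spaces agree.
Their degree tends to infinity with $g$.
\end{proof}

Fix a framing of $W_{g}$, and let $\Fr\simeq(\Omega^{h}SO(d))^{2g}$ be the space of framings that agree with it near $\partial_{0}$.
Let $\mathcal{B}_{g}$ be the component of the fixed framing in $\Fr\hq\mathcal{E}_{g}$.

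\begin{lemma}\label{lemma fundamental group}
The homomorphism $\pi_{1}\mathcal{B}_{g}\to\Sp_{2g}(\Z)$ is injective, and its image has finite index.
\end{lemma}

\begin{proof}
Consider the exact sequence
$$
\pi_{1}\mathcal{E}_{g}\to\pi_{1}\Fr\to\pi_{1}\mathcal{B}_{g}\to\pi_{0}\mathcal{E}_{g}\to\pi_{0}\Fr,
$$
in which $\pi_{i}\Fr=(\pi_{h+i}SO)^{2g}$ for $i=0,1$.
Given $\theta\in\Omega^{h}SO(h)$, we can twist a handle $D^{h}\times D^{h}$ by $(x,y)\mapsto(x,\theta(x)y)$.
This changes the framing on that handle by the stabilization of $\theta$.
The map $\pi_{h+1}SO(h)\to\pi_{h+1}SO$ is onto.
Indeed, its target vanishes unless $h\equiv7\pmod 8$, and in that case $\pi_{h+1}(SO/SO(h))=0$ \cite{pae}.
Thus, $\pi_{1}\mathcal{B}_{g}$ is the stabilizer in $\pi_{0}\mathcal{E}_{g}$ of the class of the framing.

The kernel of $\pi_{0}\mathcal{E}_{g}\to\Sp_{2g}(\Z)$ consists of products of handle twists, and acts on $\pi_{0}\Fr$ by translations via $S\pi_{h}SO(h)\to\pi_{h}SO$.
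Now $S\pi_{h}SO(h)$ is the kernel of the Euler number on $\pi_{h}SO(h+1)$, while the kernel of the surjection $\pi_{h}SO(h+1)\to\pi_{h}SO$ is generated by $TS^{h+1}$, which has Euler number $2$.
So $S\pi_{h}SO(h)\to\pi_{h}SO$ is injective with finite cokernel.
Therefore the kernel acts freely and with finitely many orbits, which proves both claims.
\end{proof}

\subsection{Euclidean bundles}

\begin{lemma}\label{lemma spivak}
Let $c\colon M\to M'$ be a map of degree one between closed connected oriented topological manifolds.
If $TM$ is stably isomorphic to $c^{*}\eta$, then $\eta$ is stably fiber homotopy equivalent to $TM'$.
\end{lemma}

\begin{proof}
The Pontryagin--Thom collapse of $M$ shows that the top homology class of the Thom spectrum of $-\eta$ is spherical.
This property characterizes the Spivak fibration of $M'$ \cite{spi}.
\end{proof}

A symplectic vector bundle has a compatible complex structure, unique up to homotopy.
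We write $\ps_{m}\in H^{2m}(-;\Z)$ for the $m$-th power sum of its Chern roots.
This class is additive, and it equals $m!\operatorname{ch}_{m}$ rationally.
On a space with a given map to the classifying space of a symplectic group, $\ps_{m}$ refers to the induced bundle.

Let $Y$ be the base point component of $\Omega^{d}(G/\Top(d))$.
It is a simple space of finite type.
An element $y\in\pi_{2m}Y=\pi_{4k}(G/\Top(d))$ has an underlying $\R^{d}$-bundle over $S^{4k}$, and we write $L_{k}(y)\in\Q$ for its Hirzebruch number.

\begin{proposition}\label{proposition alpha}
There are an integer $c\geq1$ and a class $\lambda\in H^{2m}(Y;\Z)$, obtained by looping a class in $H^{4k}(B\Top;\Z)$, with the following properties:
\begin{enumerate}[(i)]
\item We have $\langle\lambda,y\rangle=c\,m!\,L_{k}(y)$ for all $y\in\pi_{2m}Y$.
\item For every large $g$ there is a map $\alpha\colon\mathcal{B}_{g}\to Y$ with $\alpha^{*}\lambda=\pm c\,2^{m+1}\ps_{m}$.
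\end{enumerate}
\end{proposition}

\begin{proof}
By topological isotopy extension and the Alexander trick, the group of homeomorphisms of $W_{g}$ that fix the boundary is equivalent to the topological analogue of $\mathcal{E}_{g}$ (compare \cite{wei3}).
Hence, $B\mathcal{E}_{g}$ carries a topological $W_{g}$-bundle $E$ with trivialized boundary.
Attaching a trivial disk bundle gives a bundle $\pi\colon\overline{E}\to B\mathcal{E}_{g}$ of closed oriented manifolds.
After pulling back to $\mathcal{B}_{g}$, the vertical tangent bundle $T_{v}\overline{E}$ is trivialized over $E$.
It therefore descends to a bundle
$$
\eta\colon\overline{E}/E=(\mathcal{B}_{g})_{+}\wedge S^{d}\to B\Top(d).
$$

We claim that $\eta$ becomes nullhomotopic in $BG$.
As $BG$ has finite homotopy groups, it suffices to check this over finite subcomplexes of $\mathcal{B}_{g}$.
A finite complex is a homotopy retract of the double of a regular neighborhood in Euclidean space, so we may work over a closed connected oriented manifold $B\to\mathcal{B}_{g}$.
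Collapsing $E$ fiberwise then gives a degree one map $\overline{E}\to B\times S^{d}$ under which $TB\oplus\eta$ pulls back to $T\overline{E}$.
By \Cref{lemma spivak}, $\eta$ is stably fiber homotopy trivial on $B\times S^{d}$.
Since $B$ is a retract of $B\times S^{d}$, the same holds on $B_{+}\wedge S^{d}$, and the claim follows.
Lift $\eta$ to $G/\Top(d)$, and let $\alpha$ be the adjoint map, translated into the component $Y$.

Choose $c$ such that $c\,m!\,L_{k}$ comes from a class $\Lambda\in H^{4k}(B\Top;\Z)$, and let $\lambda$ be the $d$-fold looping of $\Lambda$.
Then (i) holds, and $\alpha^{*}\lambda$ is, up to sign, the pullback of $\pi_{!}\Lambda(T_{v}\overline{E})\in H^{2m}(B\mathcal{E}_{g};\Z)$.
As $h$ and $m$ are odd, the family signature theorem for topological bundles \cite[Section 2]{rw} states that
$$
\pi_{!}L_{k}(T_{v}\overline{E})=\pm2^{m+1}\operatorname{ch}_{m}(\mathcal{H}),
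$$
where $\mathcal{H}$ is the symplectic bundle formed by the middle homology of the fibers.
Hence, $\pi_{!}\Lambda(T_{v}\overline{E})\mp c\,2^{m+1}\ps_{m}$ vanishes rationally.
By \Cref{lemma stability}, a single positive integer annihilates this class for all large $g$.
We multiply $c$ and $\Lambda$ by that integer.
\end{proof}

\section{Congruence subgroups}\label{congruence subgroups}

By a \emph{symplectic lattice} we mean a finitely generated free abelian group $H$ with a unimodular alternating form.
We write $\Sp(H,N)$ for the kernel of the surjection $\Sp(H)\to\Sp(H/N)$.
A \emph{level sequence} is a sequence of positive integers $N_{s}$ such that $s!$ divides $N_{s}$, and $N_{s}$ divides $N_{s+1}$.
In this section, we show that the map $\mathcal{B}_{g}\to B\Sp_{2g}(\Z)$ has an $\ell$-adic section over the tower of congruence subgroups.

\begin{proposition}\label{proposition congruence}
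Let $V=H_{h}(W_{g})$.
There are a level sequence $N_{s}$, a tower $B_{s}$, and maps of towers over $B\Sp(V)$,
$$
B\Sp(V,N_{s})\longleftarrow B_{s}\longrightarrow\mathcal{B}_{g},
$$
of which the left one is an $\ell$-equivalence.
\end{proposition}

The proof uses embedding calculus in the following form.
Let $\mathcal{M}$ be the topological category of framed $d$-manifolds whose boundary has a collar identified with the standard framed $\R^{d-1}\times[0,1)$.
A morphism is an embedding which is the identity near the boundary, together with a path from the pulled back framing to the given one which is constant near the boundary.
Let $W\in\mathcal{M}$ be the union of the interiors of $W_{g}$ and $\partial_{0}$.
Then $\mathcal{B}_{g}\simeq B\mathcal{G}$, where $\mathcal{G}$ is a group-like union of components of $\mathcal{M}(W,W)$.

Let $U_{j}\in\mathcal{M}$ be the disjoint union of the collar and $j$ copies of $\R^{d}$, and let $\mathcal{D}_{t} \subset \mathcal{M}$ be the full subcategory on $U_{0},\dots,U_{t}$.
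For space-valued presheaves on $\mathcal{M}$, we denote by $\Map_{t}$ the derived mapping space of their restrictions to $\mathcal{D}_{t}$.
We write $X_{M}=\mathcal{M}(-,M)$ and $X=X_{W}$.
The space $X_{M}(U_{j})$ is equivalent to the space of ordered configurations of $j$ points in the interior of $M$.
In particular, $X(U_{j})$ is simply connected and of finite type.

Since the handles of $W$ have index $h\leq d-3$, the connectivity of the map
\begin{align}\label{convergence}
\mathcal{M}(W,W)\to\Map_{t}(X,X)
\end{align}
tends to infinity with $t$.
Without framings, this is the convergence theorem of Goodwillie, Klein and Weiss \cite{gw,gk} in the formulation of \cite{bw}.
The framed version follows because framed embeddings form the homotopy fiber of the map from embeddings to framings of the source, and the space of framings is a polynomial functor of degree one.

Let $X_{(s)}$ and $\widehat{X}$ be obtained by applying the functors of \Cref{preliminaries} to the spaces $X(U_{j})$.
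We put $M_{s}=\Map_{s}(X,X_{(s)})$, with the canonical map as base point.

\begin{lemma}\label{lemma mapping spaces}
Each $M_{s}$ has finitely many components and finite homotopy groups.
For $i\geq1$, the abelian group $A_{i}=\pi_{i}\mathcal{G}$ is finitely generated, and the tower $\pi_{i}M_{s}$ is pro-isomorphic to $A_{i}/\ell^{s}A_{i}$, compatibly with the maps from $A_{i}$.
\end{lemma}

\begin{proof}
We first observe that the restriction of $X$ to $\mathcal{D}_{t}$ is built from representable presheaves by finitely many homotopy pushouts.
Let $C_{0},\dots,C_{t}$ be disjoint closed subsets of $M\in\mathcal{M}$ that avoid the collar.
A configuration of at most $t$ points misses one of them.
Therefore, on $\mathcal{D}_{t}$, the presheaf $X_{M}$ is the homotopy colimit of the presheaves $X_{M\setminus\bigcup_{a\in S}C_{a}}$ for $\emptyset\neq S\subset\{0,\dots,t\}$.
If the $C_{a}$ are parallel cocores of a handle of maximal index $i\geq1$, then each of these complements has one handle of index $i$ less than $M$, and $\#S-1$ additional handles of index $i-1$.
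By induction we arrive at the manifolds $U_{j}$.
If $j>t$, we continue with $t+1$ of the copies of $\R^{d}$ as the sets $C_{a}$.

Thus $\Map_{t}(X,F)$ is obtained from the spaces $F(U_{j})$ by finitely many homotopy pullbacks, naturally in $F$.
This proves the first assertion.
On base point components, homotopy pullbacks preserve the class of nilpotent spaces of finite type and commute with $\ell$-completion \cite[Section 11.2]{mp}.
Hence, $\pi_{i}\Map_{t}(X,X)$ is a finitely generated abelian group for $i\geq1$, and
$$
\pi_{i}\Map_{t}(X,X)\otimes\Z_{\ell}\cong\pi_{i}\Map_{t}(X,\widehat{X})\cong\lim_{s}\pi_{i}\Map_{t}(X,X_{(s)}).
$$
Taking the limit over $t$ and using (\ref{convergence}), we obtain $A_{i}\otimes\Z_{\ell}\cong\lim_{s}\pi_{i}M_{s}$.
Every subgroup of finite index in $A_{i}\otimes\Z_{\ell}$ is open, so this is an isomorphism of profinite groups.
Finally, a tower of finite groups is determined up to pro-isomorphism by its limit as a profinite group.
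\end{proof}

\begin{proof}[Proof of \Cref{proposition congruence}]
The monoid $\mathcal{G}$ acts on $X$, and hence by precomposition on the tower $M_{s}$.
Let $M_{s}^{0}$ be the base point component of $M_{s}$.
Its stabilizer in $\pi_{0}\mathcal{G}$ has finite index, so by \Cref{lemma fundamental group} it is a finite index subgroup of $\Sp(V)$.
By the congruence subgroup property \cite{bms}, there is a level sequence such that this stabilizer contains $\Sp(V,N_{s})$.
Let $\mathcal{G}_{s}\subset\mathcal{G}$ be the union of the components that belong to $\Sp(V,N_{s})$, and let $\mathcal{G}^{0}$ be the identity component.
We put $B_{s}=M_{s}^{0}\hq\mathcal{G}_{s}$.
This space maps to $B\mathcal{G}\simeq\mathcal{B}_{g}$, and it fibers over $B\Sp(V,N_{s})$ with connected fiber $F_{s}=M_{s}^{0}\hq\mathcal{G}^{0}$.

We have $\pi_{1}F_{s}=\operatorname{coker}(A_{1}\to\pi_{1}M_{s})$, and for $i\geq2$ there are exact sequences
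$$
0\to\operatorname{coker}(A_{i}\to\pi_{i}M_{s})\to\pi_{i}F_{s}\to\ker(A_{i-1}\to\pi_{i-1}M_{s})\to0.
$$
By \Cref{lemma mapping spaces}, the tower of finite groups $\pi_{1}F_{s}$ is pro-trivial, and $\pi_{i}F_{s}$ is pro-isomorphic to $\ell^{s}A_{i-1}$.
Parts (a) and (b) of \Cref{lemma acyclic}, applied to successive Postnikov sections, show that the tower $F_{s}$ is acyclic.
Another application of part (a) finishes the proof.
\end{proof}

\section{Cyclic groups and symplectic lattices}\label{cyclic groups}

Let $q\geq3$ be a power of $\ell$, let $\mu_{q}\subset S^{1}$ be the group of $q$-th roots of unity, and let $x\in H^{2}(B\mu_{q};\Z)$ be the restriction of the generator of $H^{2}(BS^{1};\Z)$.
The goal of this section is to map the skeleta of $B\mu_{q}$, in the $\ell$-adic sense, to a tower of congruence subgroups (see \Cref{proposition cyclic}).

\subsection{Congruent representations}

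\begin{lemma}\label{lemma lattices}
There are a symplectic lattice $H$ and homomorphisms $\rho_{0},\rho_{1}\colon\mu_{q}\to\Sp(H)$ which are conjugate in $\Sp(H\otimes\widehat{\Z})$ and satisfy
$$
\ps_{m}(\rho_{1})-\ps_{m}(\rho_{0})=\pm4x^{m}\in H^{2m}(B\mu_{q};\Z).
$$
\end{lemma}

\begin{proof}
Let $\zeta=e^{2\pi i/q}$, $F=\Q(\zeta)$, $\mathcal{O}=\Z[\zeta]$, and $F^{+}=F\cap\R$.
The inverse different of $F$ is generated by the purely imaginary number $\delta=((\zeta-\bar{\zeta})f'(\zeta+\bar{\zeta}))^{-1}$, where $f$ is the minimal polynomial of $\zeta+\bar{\zeta}$.
For non-zero $a\in F^{+}$ we have a $\mu_{q}$-invariant alternating form
$$
\omega_{a}(u,v)=\operatorname{Tr}_{F/\Q}\big(\delta a(u_{1}\bar{v}_{1}+u_{2}\bar{v}_{2})\big)
$$
on $F^{2}$.
The pair $H=(\mathcal{O}^{2},\omega_{1})$ is a symplectic lattice, and scalar multiplication defines $\rho_{0}$.

Choose $a \in F^{+}$ to be negative, with all of its other conjugates positive.
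A non-degenerate quadratic form of rank four over a non-archimedean local field represents every non-zero element.
So for each prime $r$ we can write $a=y\bar{y}+z\bar{z}$ with $y,z\in F\otimes\Q_{r}$.
The matrix
$$
\theta_{r}=\begin{pmatrix}y&-\bar{z}\\ z&\bar{y}\end{pmatrix}
$$
is an equivariant isometry from $\omega_{a}$ to $\omega_{1}$ over $\Q_{r}$.
For almost all $r$, the element $a$ is the norm of a unit of $\mathcal{O}\otimes\Z_{r}$, and we choose $\theta_{r}\in GL_{2}(\mathcal{O}\otimes\Z_{r})$.
Hence, there is an $\mathcal{O}$-lattice $H'\subset F^{2}$ with $H'\otimes\Z_{r}=\theta_{r}^{-1}(H\otimes\Z_{r})$ for all $r$.
The form $\omega_{a}$ is unimodular on $H'$, so $(H',\omega_{a})$ is isomorphic to $H$ as a symplectic lattice.
Scalar multiplication on $H'$ defines $\rho_{1}$, and the $\theta_{r}$ provide the conjugation.

The space $F^{2}\otimes\R$ is an orthogonal sum of copies of $\C^{2}$, one for each real place of $F^{+}$.
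On each summand, one of $\pm i$ is an invariant compatible complex structure.
The signs for $\omega_{1}$ and $\omega_{a}$ differ exactly at the place where $a$ is negative.
As unitary representations we therefore have $\rho_{1}-\rho_{0}=\pm2(\chi-\bar{\chi})$, where $\chi$ is the inclusion $\mu_{q}\subset S^{1}$.
As $m$ is odd, $\ps_{m}(\chi-\bar{\chi})=2x^{m}$.
\end{proof}

\subsection{A contractible poset}
For $a\geq1$, let $\mathcal{P}_{a}$ be the set of pairs $(A,\pi)$, where $A$ is a direct summand of the abelian group $H^{a}$, and $\pi\colon A\to H$ is a form-preserving surjection.
The kernel of $\pi$ is then the radical of $A$, and every linear section of $\pi$ is an isometric embedding.
We write $(A,\pi)\leq(A',\pi')$ if $A\subset A'$ and $\pi'|_{A}=\pi$.

\begin{lemma}\label{lemma poset}
The inclusion $\mathcal{P}_{a}\to\mathcal{P}_{a+1}$ is nullhomotopic.
\end{lemma}

\begin{proof}
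Consider the order-preserving map
$$
\mathcal{P}_{a}\times\mathcal{P}_{2}\to\mathcal{P}_{a+1},\qquad\big((A,\pi),(C,\kappa)\big)\mapsto\big((\pi\oplus1)^{-1}C,\ \kappa\circ(\pi\oplus1)\big),
$$
where $\pi\oplus1\colon A\oplus H\to H\oplus H$.
For $C=H\oplus0$ it restricts to the inclusion.
For $C=0\oplus H$ it sends $A$ to $\ker\pi\oplus H$, which dominates the constant element $0\oplus H$.
It remains to connect these two choices of $C$ in $\mathcal{P}_{2}$.

Write $H=L\oplus L'$ as a sum of Lagrangians.
Let $e_{0},\dots,e_{3}\colon H\to H^{2}$ be the isometric embeddings that send $u+u'$, with $u\in L$ and $u'\in L'$, to
$$
(u+u',0),\qquad(u+u',u),\qquad(u,u+u'),\qquad(0,u+u').
$$
For $i=0,1,2$, the image $R_{i}$ of $e_{i+1}-e_{i}$ is an isotropic direct summand orthogonal to $e_{i}H$.
Thus $e_{i}H\oplus R_{i}$, with the map $e_{i}^{-1}\oplus0$, dominates both $(e_{i}H,e_{i}^{-1})$ and $(e_{i+1}H,e_{i+1}^{-1})$.
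\end{proof}

Put $V=H^{a}$.
To $(A,\pi)\in\mathcal{P}_{a}$ we assign the groups
$$
Q_{A}=\{\theta\in\Sp(V)\,;\,(\theta-1)V\subset A\},\qquad Q_{A}(N)=Q_{A}\cap\Sp(V,N).
$$
They increase with $A$, and do not depend on $\pi$.
An element of $Q_{A}$ preserves $A$, and fixes $A^{\perp}\supset\ker\pi$ pointwise.
Hence, $\pi$ induces a homomorphism $\pi_{*}\colon Q_{A}\to\Sp(H)$, and these homomorphisms are compatible with the partial order.
A section $e$ of $\pi$ gives a section of $\pi_{*}$, namely
\begin{align}\label{section}
j_{e}(\theta)=e\theta e^{-1}\oplus1\quad\text{on}\quad V=eH\oplus(eH)^{\perp}.
\end{align}
The same formulas over $\R$ define a Lie group $Q_{A}^{\R}\subset\Sp(V\otimes\R)$ with a split surjection onto $\Sp(H\otimes\R)$.

\begin{lemma}\label{lemma unipotent}
For every level sequence, $BQ_{A}(N_{s})\to B\Sp(H,N_{s})$ is an $\ell$-equivalence.
The map $BQ_{A}^{\R}\to B\Sp(H\otimes\R)$ is a homotopy equivalence.
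\end{lemma}

\begin{proof}
Since $A$ is a direct summand, $\pi_{*}$ maps $Q_{A}(N)$ into $\Sp(H,N)$, and it does so surjectively by (\ref{section}).
The kernel $U$ of $\pi_{*}$ acts trivially on the subquotients of $0\subset\ker\pi\subset A\subset V$.
It is thus the group of integral points of a unipotent algebraic group, so it is finitely generated and nilpotent, and its congruence subgroups are cofinal among its subgroups of finite index.
Now apply parts (c) and (a) of \Cref{lemma acyclic}.
Over $\R$, the kernel is contractible.
\end{proof}

\subsection{Passing to congruence subgroups}

\begin{proposition}\label{proposition cyclic}
Let $K$ be a finite connected complex with a map to $B\mu_{q}$.
There are symplectic lattices $V$ of arbitrarily large rank such that for every level sequence there is a diagram
$$
K\stackrel{w}{\longrightarrow}S_{s}\stackrel{v}{\longleftarrow}T_{s}\stackrel{u}{\longrightarrow}B\Sp(V,N_{s})
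$$
with the following properties:
\begin{enumerate}[(i)]
\item The maps $u$ and $v$ are maps of towers, $v$ is an $\ell$-equivalence, and the maps $w$ for different $s$ are compatible up to homotopy.
\item There is a class $z\in H^{2m}(S_{1};\Z)$ with $v^{*}z=u^{*}\ps_{m}$ and $w^{*}z=\pm4x^{m}$.
\end{enumerate}
\end{proposition}

\begin{proof}
Take $H$, $\rho_{0}$ and $\rho_{1}$ from \Cref{lemma lattices}.
We may assume that $K$ is a simplicial complex.
Let $\widetilde{K}\to K$ be the principal $\mu_{q}$-bundle.

\textit{Step 1.}
Let $\mu_{q}$ act on $\mathcal{P}_{a}$ by $\zeta\cdot(A,\pi)=(A,\rho_{0}(\zeta)\pi)$.
By \Cref{lemma poset}, the union of the $\mathcal{P}_{a}$ is contractible.
Hence, for all large $a$, there is an equivariant simplicial map $f$ from a subdivision of $\widetilde{K}$ to the nerve of $\mathcal{P}_{a}$.
We put $V=H^{a}$.

We pass to the barycentric subdivision, whose simplices are chains $\sigma=(\tau_{0}\subset\dots\subset\tau_{j})$ of old simplices, and put $(A_{\sigma},\pi_{\sigma})=\max f(\tau_{0})$.
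This assignment is equivariant, and $(A_{\sigma},\pi_{\sigma})\leq(A_{\sigma'},\pi_{\sigma'})$ whenever $\sigma'$ is a face of $\sigma$.
For each new vertex $\tau$ we choose, equivariantly, a linear section $e_{\tau}$ of $\min f(\tau)$.
Since $\min f(\tau_{i})\leq\max f(\tau_{0})$, the sections at the vertices of $\sigma$ are all sections of $\pi_{\sigma}$.
Extending affinely, we get a continuous family of isometric embeddings $e_{b}\colon H\otimes\R\to V\otimes\R$, $b\in\widetilde{K}$.
It satisfies $e_{\zeta b}=e_{b}\rho_{0}(\zeta)^{-1}$, and $e_{b}$ is a section of $\pi_{\sigma}\otimes\R$ for $b\in\sigma$.

\textit{Step 2.}
Using the bar construction for classifying spaces, we define
$$
T_{s}=\Big(\bigcup_{\sigma}\sigma\times BQ_{A_{\sigma}}(N_{s})\Big)\Big/\mu_{q}\ \subset\ K\times B\Sp(V,N_{s}),\qquad
S_{s}=\widetilde{K}\times_{\mu_{q}}B\Sp(H,N_{s}).
$$
In the first formula, $\mu_{q}$ acts only on $\widetilde{K}$, which makes sense because $A_{\zeta\sigma}=A_{\sigma}$.
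In the second, it acts on $\Sp(H,N_{s})$ by conjugation through $\rho_{0}$.
Let $u$ be the projection, and let $v$ be given over $\sigma$ by $B(\pi_{\sigma})_{*}$.
The space $T_{s}$ is built over the skeleta of $K$ by attaching $\sigma\times BQ_{A_{\sigma}}(N_{s})$ along $\partial\sigma\times BQ_{A_{\sigma}}(N_{s})$, and $S_{s}$ is built in the same way from the spaces $\sigma\times B\Sp(H,N_{s})$.
By \Cref{lemma unipotent} and the five lemma, $v$ is an $\ell$-equivalence.

\textit{Step 3.}
Replacing the discrete groups by the corresponding Lie groups, we get a diagram $S^{\R}\leftarrow T^{\R}\to B\Sp(V\otimes\R)$ that receives a map from the diagram of Step 2.
We keep the names $v$ and $u$.
By the same induction, $v\colon T^{\R}\to S^{\R}$ is an isomorphism on integral cohomology.
It has a section $\iota$, given over $b\in\widetilde{K}$ by $Bj_{e_{b}}$ (see (\ref{section})).

Let $\mathcal{T}$ be the symplectic bundle on $S^{\R}=\widetilde{K}\times_{\mu_{q}}B\Sp(H\otimes\R)$ associated with the representation $(\theta,\zeta)\mapsto\theta\rho_{0}(\zeta)$ of $\Sp(H\otimes\R)\rtimes\mu_{q}$.
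By (\ref{section}), the bundle classified by $u\circ\iota$ is $\mathcal{T}\oplus\mathcal{N}$, where $\mathcal{N}$ is pulled back from the bundle on $K$ with fibers $(\operatorname{im}e_{b})^{\perp}$.
The latter is complementary, in a trivial bundle, to the flat bundle of $\rho_{0}$.
So the class $z=\ps_{m}(\mathcal{T})-\ps_{m}(\rho_{0})$ satisfies $\iota^{*}u^{*}\ps_{m}=z$.
As $\iota^{*}$ is inverse to $v^{*}$, we get $u^{*}\ps_{m}=v^{*}z$.
We restrict $z$ to $S_{1}$.

\textit{Step 4.}
Let $\widehat{\theta}\in\Sp(H\otimes\widehat{\Z})$ satisfy $\widehat{\theta}\rho_{1}\widehat{\theta}^{-1}=\rho_{0}$, and choose $\theta_{s}\in\Sp(H)$ congruent to $\widehat{\theta}$ modulo $N_{s}$.
Then
$$
\mu_{q}\to\Sp(H,N_{s})\rtimes\mu_{q},\qquad\zeta\mapsto\big(\theta_{s}\rho_{1}(\zeta)\theta_{s}^{-1}\rho_{0}(\zeta)^{-1},\ \zeta\big)
$$
is a homomorphism which splits the projection.
Since $S_{s}\to K$ is the homotopy pullback of $B(\Sp(H,N_{s})\rtimes\mu_{q})\to B\mu_{q}$, we obtain a section $w\colon K\to S_{s}$.
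Replacing $\theta_{s}$ by $\theta_{s+1}$ conjugates the splitting by an element of $\Sp(H,N_{s})$, so these sections are compatible up to homotopy.
Finally, $w^{*}\mathcal{T}$ is the flat bundle of $\rho_{1}$, whence $w^{*}z=\ps_{m}(\rho_{1})-\ps_{m}(\rho_{0})=\pm4x^{m}$.
\end{proof}

\section{Disk bundles and the signature}\label{obstruction}

In this section, $m$ is any integer with $1\leq m\leq2k-2$.
We put $n=4k-1$, $p=2m-1$, and $d=n-p=2h\geq4$.
The following proposition should be compared with the results of Weiss \cite{wei1,wei2}, which are obtained from algebraic $K$-theory.

\begin{proposition}\label{proposition obstruction}
If $\Sigma\in\Gamma^{n}_{2m-1}$ bounds a connected parallelizable manifold $P$, then $\sign P$ is divisible by $2^{m}$.
\end{proposition}

We first set up the proof.
An element of $\pi_{p-1}\Diff_{\partial}(D^{d})$ classifies a disk bundle $D\to D^{p}$ which is identified with the product bundle near $\partial D=\partial(D^{p}\times D^{d})$.
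By assumption, we can choose it so that $\Sigma$ is obtained from the boundary of the box $D^{p}\times D^{d}\times[0,1]$ by replacing the top face with $D$.
The vertical tangent bundle of $D$ is trivialized near $\partial D$, and so it extends to a bundle $\tau$ of rank $d$ over $\Sigma$.
Using the Euclidean framing of the box outside $D$, we have $TP|_{\Sigma}=\tau\oplus\R^{2m}$.
A framing of $P$ thus gives a trivialization $\phi$ of $\tau\oplus\R^{2m}$.

For a spin bundle $\eta$ of rank $2r$, let $\Delta(\eta)$ be its complex spinor bundle, which has rank $2^{r}$.
As $\widetilde{KU}(\Sigma)=0$, there is a trivialization $\omega$ of $\Delta(\tau)\oplus\C^{b}$ for some $b$.
We may assume that $\phi$ and $\omega$ are standard on the disk $\Sigma\setminus D$.
Since $\Delta(\tau\oplus\R^{2m})=2^{m}\Delta(\tau)$, both $\phi$ and $\omega$ induce trivializations of $2^{m}(\Delta(\tau)\oplus\C^{b})$.
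They differ by an element
$$
\delta\in\pi_{n}(U)\cong\Z.
$$
\Cref{proposition obstruction} follows from the next two lemmas.

\begin{lemma}
We have $\delta\equiv0\pmod{2^{m}}$.
\end{lemma}

\begin{proof}
By the Alexander trick, $D$ is trivial as a topological bundle relative to $\partial D$.
This gives a trivialization $t$ of $\tau$ as a topological bundle, and a homeomorphism from $\Sigma$ to the boundary of the box under which $t\oplus\R^{2m}$ is the Euclidean framing.
Glue the box to $P$ along this homeomorphism.
The tangent bundle of the resulting closed topological manifold is pulled back, by a degree one map, from the bundle on $S^{4k}$ that is clutched by the difference of $\phi$ and $t \oplus \R^{2m}$.
By \Cref{lemma spivak}, $\phi$ and $t$ define the same stable fiber homotopy trivialization of $\tau$.

The pair $(\tau,t)$ defines a class in $\pi_{n}$ of the homotopy fiber of $B\mathrm{Spin}(d)\to BSG(d)$, where $SG(d)$ is the monoid of degree one self-maps of $S^{d-1}$.
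This group is finite.
Indeed, the rational homotopy of $B\mathrm{Spin}(d)$ lies in even degrees, and it surjects onto that of $BSG(d)\simeq_{\Q}K(\Q,d)$.
Hence, $\tau$ extends, together with its fiber homotopy trivialization, to a spin bundle $\tau'$ of rank $d$ over $Z=\Sigma\cup_{M}e^{4k}$, where the cell is attached with some degree $M\geq1$.
By means of $\phi$, the bundle $\tau'\oplus\R^{2m}$ descends to a bundle $\tau''$ on $Z/\Sigma=S^{4k}$.
By the first paragraph, its stable fiber homotopy trivialization descends as well.

The $K$-theory Thom class of a spin bundle $\eta$ of rank $2r$ satisfies $\psi^{2}U_{\eta}=\Delta(\eta)U_{\eta}$, where $\psi^{2}$ is the Adams operation \cite{bott}.
A stable fiber homotopy trivialization identifies $U_{\eta}$ with the product of a unit $w\in1+\widetilde{KU}$ and the Thom class of the trivial bundle.
It follows that $\Delta(\eta)=2^{r}\psi^{2}(w)/w$.
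For $\tau''$ we write $w=1+a\beta$, where $\beta$ generates $\widetilde{KU}(S^{4k})$, and we put $a'=2^{h}(2^{2k}-1)a$.
The unit for $\tau'$ is the pullback of $w$.
So the reduced classes of the spinor bundles are
$$
[\Delta(\tau'')]=2^{m}a'\in\widetilde{KU}(S^{4k})=\Z,\qquad[\Delta(\tau')]=a'\in\widetilde{KU}(Z)=\Z/M.
$$
By means of $\omega$, the bundle $\Delta(\tau')\oplus\C^{b}$ descends to $S^{4k}$, with a reduced class $a''\equiv a'\pmod M$.
The two descents of $2^{m}(\Delta(\tau')\oplus\C^{b})$ differ by the image of $\delta$ under the coboundary $KU^{-1}(\Sigma)\to\widetilde{KU}(Z/\Sigma)$, which is multiplication by $\pm M$.
Thus $\pm M\delta=2^{m}(a''-a')\in2^{m}M\Z$.
\end{proof}

\begin{lemma}
We have $\sign P\equiv\pm\delta\pmod{2^{m}}$.
\end{lemma}

\begin{proof}
Embed the box in $T^{p}\times T^{d}\times[-1,1]$, where $T^{p}$ and $T^{d}$ are tori, and replace it by $P$.
We obtain a framed manifold $X$ whose boundary fibers over $T^{p}$.
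Each fiber is homeomorphic to two copies of $T^{d}$.
The vertical tangent bundle of $\partial X$ equals $\tau$ on $D$ and is trivial elsewhere; we denote it by $\tau$ again, so that $TX|_{\partial X}=\tau\oplus\R^{2m}$.
Let $\mathcal{L}$ be the flat line bundle on $X$ induced by a non-trivial unitary character of $\pi_{1}T^{d}$, extended trivially over $P$.
The cohomology of the fibers with coefficients in $\mathcal{L}$ vanishes, and hence so does $H^{*}(\partial X;\mathcal{L})$.

Choose a horizontal distribution and a vertical metric $g_{v}$ on $\partial X$.
Give $X$ a metric which near the boundary is the product with $g_{\varepsilon}=\varepsilon^{-2}g_{T^{p}}+g_{v}$, where $g_{T^{p}}$ is flat.
For a Hermitian bundle $F$ on $X$ with a connection of product type near $\partial X$, let $\ind(F) \in \Z$ be the index of the Dirac operator twisted by $F\otimes\mathcal{L}$, with the boundary condition of Atiyah, Patodi and Singer \cite{aps}.
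For the Levi-Civita connection, $\ind(\Delta(TX))$ is the $\mathcal{L}$-twisted signature of $X$, because $H^{*}(\partial X;\mathcal{L})=0$.
By additivity, this is $\sign P$.

Equip $\tau$ with the vertical projection of the Levi-Civita connection, which does not depend on $\varepsilon$.
The fiberwise Dirac operator twisted by $\Delta(\tau)\otimes\mathcal{L}$ is the de Rham operator of the fiber with coefficients in $\mathcal{L}$, so it is invertible.
By the adiabatic estimate of Bismut and Cheeger \cite[Section 4]{bc}, the spectrum of the Dirac operator of $(\partial X,g_{\varepsilon})$ twisted by $\Delta(\tau)\otimes\mathcal{L}$ is then bounded away from zero, uniformly for small $\varepsilon$.
The Levi-Civita connection on $TX|_{\partial X}=\tau\oplus\R^{2m}$ differs from the direct sum connection by terms given by the second fundamental form of the fibers and the curvature of the horizontal distribution.
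These terms have $g_{\varepsilon}$-norm $O(\varepsilon)$.
So for small $\varepsilon$, the boundary operator stays invertible along the linear path between the two connections.
Therefore, we still have $\ind(\Delta(TX))=\sign P$ for a connection on $\Delta(TX)$ which restricts to the direct sum connection on $\Delta(TX)|_{\partial X}=2^{m}\Delta(\tau)$.

Let $F$ be the trivial bundle of rank $2^{h}+b$ on $X$, with a connection that corresponds over $\partial X$ under $\omega$ to the one on $\Delta(\tau)\oplus\C^{b}$.
The bundles $\Delta(TX)\oplus\C^{2^{m}b}$ and $2^{m}F$ are now isomorphic over $\partial X$ as bundles with connection.
In the difference of their index formulas the boundary terms cancel.
Since $\widehat{A}(X)=1$, what remains is the Chern character of the difference class in $KU(X,\partial X)$, evaluated on the fundamental class.
Both bundles are trivialized over $X$, and the isomorphism over $\partial X$ is given by $\delta$ on $D$ and by the identity elsewhere.
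Consequently,
$$
\sign P+2^{m}b\ind(\C)-2^{m}\ind(F)=\pm\delta.
$$
The claim follows.
\end{proof}

\section{Proof of \Cref{main theorem}}\label{proof of main theorem}

We return to the assumptions of \Cref{bundle theorem}, and take $Y$, $\lambda$ and $c$ from \Cref{proposition alpha}.
Note that they do not depend on $\ell$ or $q$.

\begin{proposition}\label{proposition map from skeleton}
Let $q\geq3$ be a power of a prime $\ell$, and let $K$ be a skeleton of positive even dimension in the standard cell structure of $B\mu_{q}$.
There is a map $f\colon K\to Y$ with $f^{*}\lambda=\pm c\,2^{m+3}x^{m}$.
\end{proposition}

\begin{proof}
Choose $V$ as in \Cref{proposition cyclic}, of a rank $2g$ so large that \Cref{proposition alpha} applies, and identify it with $H_{h}(W_{g})$.
Using the level sequence of \Cref{proposition congruence}, we obtain a diagram
$$
K\stackrel{w}{\longrightarrow}S_{s}\stackrel{v}{\longleftarrow}T_{s}\stackrel{u}{\longrightarrow}B\Sp(V,N_{s})\longleftarrow B_{s}\longrightarrow\mathcal{B}_{g}
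$$
in which the arrows pointing to the left are $\ell$-equivalences.
The reduced homology of $K$ is a finite $\ell$-group.
By \Cref{lemma completion}, the diagram induces a map $\Phi\colon[\mathcal{B}_{g},Z]\to[K,Z]$, natural in the simple space $Z$ of finite type.
For $Z=K(\Z,2m)$ and any integer $r$, \Cref{proposition cyclic}(ii) gives $\Phi(r\ps_{m})=w^{*}(rz)=\pm4rx^{m}$.
We put $f=\Phi(\alpha)$.
By naturality,
$$
f^{*}\lambda=\Phi(\alpha^{*}\lambda)=\Phi(\pm c\,2^{m+1}\ps_{m})=\pm c\,2^{m+3}x^{m},
$$
as required.
\end{proof}

\begin{proof}[Proof of \Cref{bundle theorem}]
Put $r=c\,m!\,2^{m+3}$, and let $I=\langle\lambda,\pi_{2m}Y\rangle\subset\Z$.
By \Cref{proposition alpha}(i), the bundle $\xi$ exists if $r\in I$.
As $I$ is a subgroup, it suffices to show that $r\in I+\ell^{s}\Z$ for every prime $\ell$ and every $s \geq 1$.

Write $Y=\Omega Y'$ with $Y'$ simply connected, so that $\lambda$ is the looping of a class $\lambda'\in H^{2m+1}(Y';\Z)$.
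Let $\ell^{e}$ annihilate the $\ell$-primary torsion of the finitely generated group $\pi_{2m}Y'$.
We use the Moore spaces $Z_{j}=S^{2m}\cup_{\ell^{j}}e^{2m+1}$.

Consider the map $(S^{2})^{m}\to BS^{1}$ that classifies the sum of the $m$ generators.
It pulls $x^{m}$ back to $m!$ times the top class.
The top cell of $(S^{2})^{m}$ splits off after one suspension, so we obtain a map $S^{2m+1}\to S^{1}\wedge BS^{1}$ on which the suspension of $x^{m}$ has value $m!$.
We precompose it with the pinch map $Z_{s+e}\to S^{2m+1}$.

The map $S^{1}\wedge B\mu_{\ell^{\infty}}\to S^{1}\wedge BS^{1}$ is an $\F_{\ell}$-homology equivalence of simply connected spaces.
Hence, the homotopy groups of its fiber are uniquely $\ell$-divisible, and our map from $Z_{s+e}$ lifts to $S^{1}\wedge B\mu_{\ell^{\infty}}$.
By compactness, the lift factors through $S^{1}\wedge K$ for some $q$ and $K$ as in \Cref{proposition map from skeleton}.
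Composing with the adjoint of $f$, we get a map $Z_{s+e}\to Y'$ that pulls $\lambda'$ back to
$$
\pm r\in H^{2m+1}(Z_{s+e};\Z)=\Z/\ell^{s+e}.
$$
Finally, we precompose with the map $Z_{s}\to Z_{s+e}$ which has degree $\ell^{e}$ on the bottom cell and degree one on the top cell.
By the choice of $e$, the composite is nullhomotopic on the bottom cell.
It thus factors through an element $y\in\pi_{2m+1}Y'=\pi_{2m}Y$, and $\langle\lambda,y\rangle\equiv\pm r\pmod{\ell^{s}}$.
This proves the existence of $\xi$.

For the last assertion, recall from \cite{ks} that $L_{k}/8$ defines an isomorphism $\pi_{4k}(G/\Top)\cong\Z$, and that the composite
$$
\pi_{4k}(G/\Top)\to\pi_{4k}(B\Top)\to\pi_{n}(\Top/O)\cong\Theta_{n},\qquad n=4k-1,
$$
sends a generator to $\pm\Sigma_{M}$.
Hence, the boundary of $\xi$ in $\pi_{n}(\Top(d)/O(d))$ stabilizes to $\pm2^{m}\Sigma_{M}$.
Under Morlet's isomorphism $\pi_{n}(\Top(d)/O(d))\cong\pi_{n-d-1}\Diff_{\partial}(D^{d})$, stabilization corresponds to the homomorphism of \Cref{definition gromoll} (see \cite{bl} and \cite[Section 2]{cs}).
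Since $n-d=2m-1$, we conclude that $2^{m}\Sigma_{M}\in\Gamma^{n}_{2m-1}$.
\end{proof}

\begin{proof}[Proof of \Cref{main theorem}]
The statement about special generic maps is \Cref{proposition special generic} below.
If $\Sigma$ has odd order, then $\Sigma\in2^{2k-3}\cdot bP_{4k}$.
\Cref{bundle theorem} for $m=2k-3$ gives $\gamma(\Sigma)\geq4k-7=n-6$.

Now let $\Sigma=r\Sigma_{M}$ have even order, and write $\nu=\nu(\Sigma)$.
By (\ref{order}) we have $\nu\leq2k-2$.
For $\nu=0$ the lower bound is trivial.
Otherwise, let $m$ be the largest odd integer with $m\leq\nu$.
Then $m\leq2k-3$, and \Cref{bundle theorem} gives $\gamma(\Sigma)\geq2m-1\geq2\nu-3$.

For the upper bound, define $m$ by $\gamma(\Sigma)\in\{2m-1,2m\}$.
Since $\gamma(\Sigma)\leq n-4$, we have $m\leq2k-2$.
As $\Sigma$ bounds a parallelizable manifold of signature $8r$, \Cref{proposition obstruction} gives $m\leq\nu+3$.
Hence $\gamma(\Sigma)\leq2\nu+6$.
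\end{proof}

\section{Special generic maps}\label{special generic maps}

Wrazidlo \cite{wra1} showed that every element of $\Gamma^{n}_{p}$ has a special generic map to $\R^{p}$ whose Stein factorization is a disk, and he left the converse open.
We prove the converse with no assumption on the Stein factorization.
For $p=n$, special generic maps exist on all homotopy spheres by Eliashberg's theorem \cite{eli}.

\begin{proposition}\label{proposition special generic}
Let $n\geq7$ and $1\leq p<n$.
A homotopy sphere $\Sigma\in\Theta_{n}$ has a special generic map to $\R^{p}$ if and only if $\Sigma\in\Gamma^{n}_{p}$.
\end{proposition}

\begin{proof}
The case $p=1$ is classical, so let $p\geq2$.
Put $d=n-p$, and regard $\Diff_{\partial}(D^{d})$ as a subgroup of $\Diff(S^{d})$.
For a compact $p$-manifold $B$ and a smooth family $\beta\colon\partial B\to\Diff_{\partial}(D^{d})$, let
$$
M(B,\beta)=(B\times S^{d})\cup_{\beta}(\partial B\times D^{d+1}).
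$$
If $\beta$ is supported in a disk $D^{p-1}\subset\partial B$, then the gluing map is supported in $D^{p-1}\times D^{d}$, and hence
\begin{align}\label{connected sum}
M(B,\beta)\cong\partial(B\times D^{d+1})\,\#\,\Sigma_{\beta}.
\end{align}
Here $\Sigma_{\beta}\in\Gamma^{n}_{p}$ is, up to sign, the image of $[\beta]\in\pi_{p-1}\Diff_{\partial}(D^{d})$.

Suppose that $\Sigma\in\Gamma^{n}_{p}$.
The orthogonal projection $S^{n}\to\R^{p}$ is special generic.
By (\ref{connected sum}), $\Sigma$ is obtained by cutting $S^{n}$ along the preimage of the sphere of radius $1/2$, and regluing by a diffeomorphism that commutes with the projection.
This yields a special generic map on $\Sigma$, as in \cite{wra1}.

Conversely, suppose that $\Sigma$ has a special generic map to $\R^{p}$, with Stein factorization $B$.
By Saeki's structure theorem \cite[Section 2 and Proposition 4.1]{sae1}, $B$ is a compact contractible $p$-manifold.
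Moreover, $\Sigma$ is the union of a smooth $S^{d}$-bundle over $B$ and a linear $D^{d+1}$-bundle over $\partial B$, glued by an isomorphism of smooth bundles over $\partial B$.
We trivialize the first bundle.
The second bundle together with the gluing map is then classified by a map $\partial B\to\Diff(S^{d})/O(d+1)$, and homotopic maps give diffeomorphic manifolds.
Since $\Diff_{\partial}(D^{d})\to\Diff(S^{d})/O(d+1)$ is a weak equivalence, we have $\Sigma\cong M(B,\beta)$ for some $\beta$.
After changing the trivialization by a constant diffeomorphism, $\beta$ takes values in the identity component.

Now $\partial B$ is a homology sphere, so the complement of an open disk in $\partial B$ is acyclic.
Every map from an acyclic complex to a connected topological group is nullhomotopic.
We may therefore assume that $\beta$ is supported in a disk, so that (\ref{connected sum}) applies.
The manifold $B\times D^{d+1}$ is contractible, and its boundary is simply connected, being the double of $B\times D^{d}$.
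By the $h$-cobordism theorem it is a disk.
Thus $\Sigma\cong\Sigma_{\beta}$, and $\Sigma\in\Gamma^{n}_{p}$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{abk} P.L. Antonelli, D. Burghelea, P.J. Kahn, \emph{Gromoll groups, $\operatorname{Diff}S^{n}$ and bilinear constructions of exotic spheres}, Bull. Amer. Math. Soc. \textbf{76} (1970).

\bibitem{aps} M.F. Atiyah, V.K. Patodi, I.M. Singer, \emph{Spectral asymmetry and Riemannian geometry I, II}, Math. Proc. Cambridge Philos. Soc. \textbf{77}, \textbf{78} (1975).

\bibitem{bms} H. Bass, J. Milnor, J.-P. Serre, \emph{Solution of the congruence subgroup problem for $SL_{n}$ $(n\geq3)$ and $Sp_{2n}$ $(n\geq2)$}, Publ. Math. IH\'ES \textbf{33} (1967).

\bibitem{bc} J.-M. Bismut, J. Cheeger, \emph{$\eta$-invariants and their adiabatic limits}, J. Amer. Math. Soc. \textbf{2} (1989).

\bibitem{bw} P. Boavida de Brito, M. Weiss, \emph{Manifold calculus and homotopy sheaves}, Homology Homotopy Appl. \textbf{15} (2013).

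\bibitem{bott} R. Bott, \emph{Lectures on $K(X)$}, Benjamin, 1969.

\bibitem{bk} A.K. Bousfield, D.M. Kan, \emph{Homotopy limits, completions and localizations}, Lecture Notes in Math. \textbf{304}, Springer, 1972.

\bibitem{bl} D. Burghelea, R. Lashof, \emph{The homotopy type of the space of diffeomorphisms I, II}, Trans. Amer. Math. Soc. \textbf{196} (1974).

\bibitem{ce} F. Calegari, M. Emerton, \emph{Homological stability for completed homology}, Math. Ann. \textbf{364} (2016).

\bibitem{cerf} J. Cerf, \emph{La stratification naturelle des espaces de fonctions diff\'erentiables r\'eelles et le th\'eor\`eme de la pseudo-isotopie}, Publ. Math. IH\'ES \textbf{39} (1970).

\bibitem{cs} D. Crowley, T. Schick, \emph{The Gromoll filtration, $KO$-characteristic classes and metrics of positive scalar curvature}, Geom. Topol. \textbf{17} (2013).

\bibitem{css} D. Crowley, T. Schick, W. Steimle, \emph{Harmonic spinors and metrics of positive curvature via the Gromoll filtration and Toda brackets}, J. Topol. \textbf{11} (2018).

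\bibitem{del} P. Deligne, \emph{Extensions centrales non r\'esiduellement finies de groupes arithm\'etiques}, C. R. Acad. Sci. Paris \textbf{287} (1978).

\bibitem{eli} Y. Eliashberg, \emph{On singularities of folding type}, Math. USSR Izv. \textbf{4} (1970).

\bibitem{grw1} S. Galatius, O. Randal-Williams, \emph{Stable moduli spaces of high-dimensional manifolds}, Acta Math. \textbf{212} (2014).

\bibitem{grw2} S. Galatius, O. Randal-Williams, \emph{Homological stability for moduli spaces of high dimensional manifolds I}, J. Amer. Math. Soc. \textbf{31} (2018).

\bibitem{grw3} S. Galatius, O. Randal-Williams, \emph{Algebraic independence of topological Pontryagin classes}, J. Reine Angew. Math. \textbf{802} (2023).

\bibitem{gk} T.G. Goodwillie, J.R. Klein, \emph{Multiple disjunction for spaces of smooth embeddings}, J. Topol. \textbf{8} (2015).

\bibitem{gw} T.G. Goodwillie, M. Weiss, \emph{Embeddings from the point of view of immersion theory II}, Geom. Topol. \textbf{3} (1999).

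\bibitem{gro} D. Gromoll, \emph{Differenzierbare Strukturen und Metriken positiver Kr\"ummung auf Sph\"aren}, Math. Ann. \textbf{164} (1966).

\bibitem{hat} A. Hatcher, \emph{A proof of the Smale conjecture, $\operatorname{Diff}(S^{3})\simeq O(4)$}, Ann. of Math. \textbf{117} (1983).

\bibitem{km} M. Kervaire, J. Milnor, \emph{Groups of homotopy spheres I}, Ann. of Math. \textbf{77} (1963).

\bibitem{ks} R. Kirby, L. Siebenmann, \emph{Foundational essays on topological manifolds, smoothings, and triangulations}, Ann. of Math. Studies \textbf{88}, 1977.

\bibitem{kk} M. Krannich, A. Kupers, \emph{Pontryagin--Weiss classes and a rational decomposition of spaces of homeomorphisms}, arXiv:2504.20265.

\bibitem{kre} M. Kreck, \emph{Isotopy classes of diffeomorphisms of $(k-1)$-connected almost-parallelizable $2k$-manifolds}, Lecture Notes in Math. \textbf{763}, Springer, 1979.

\bibitem{kup} A. Kupers, \emph{Some finiteness results for groups of automorphisms of manifolds}, Geom. Topol. \textbf{23} (2019).

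\bibitem{mp} J.P. May, K. Ponto, \emph{More concise algebraic topology}, University of Chicago Press, 2012.

\bibitem{mez} F. Mezher, \emph{Residual finiteness of some automorphism groups of high dimensional manifolds}, preprint, 2024.

\bibitem{pae} G.F. Paechter, \emph{The groups $\pi_{r}(V_{n,m})$ I}, Quart. J. Math. Oxford \textbf{7} (1956).

\bibitem{rw} O. Randal-Williams, \emph{The family signature theorem}, Proc. Roy. Soc. Edinburgh Sect. A \textbf{154} (2024); arXiv:2204.11696.

\bibitem{sae1} O. Saeki, \emph{Topology of special generic maps of manifolds into Euclidean spaces}, Topology Appl. \textbf{49} (1993).

\bibitem{sae2} O. Saeki, \emph{Topology of special generic maps into $\R^{3}$}, Mat. Contemp. \textbf{5} (1993).

\bibitem{sae3} O. Saeki, \emph{Cobordism groups of special generic functions and groups of homotopy spheres}, Japan. J. Math. \textbf{28} (2002).

\bibitem{ser} J.-P. Serre, \emph{Galois cohomology}, Springer, 1997.

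\bibitem{spi} M. Spivak, \emph{Spaces satisfying Poincar\'e duality}, Topology \textbf{6} (1967).

\bibitem{sus} A. Suslin, M. Wodzicki, \emph{Excision in algebraic $K$-theory}, Ann. of Math. \textbf{136} (1992).

\bibitem{wei1} M. Weiss, \emph{Pinching and concordance theory}, J. Differential Geom. \textbf{38} (1993).

\bibitem{wei2} M. Weiss, \emph{Sph\`eres exotiques et l'espace de Whitehead}, C. R. Acad. Sci. Paris S\'er. I Math. \textbf{303} (1986).

\bibitem{wei3} M. Weiss, \emph{Rational Pontryagin classes of Euclidean fiber bundles}, Geom. Topol. \textbf{25} (2021).

\bibitem{wra1} D.J. Wrazidlo, \emph{Standard special generic maps of homotopy spheres into Euclidean spaces}, Topology Appl. \textbf{234} (2018).

\bibitem{wra2} D.J. Wrazidlo, \emph{Cusp cobordism group of Morse functions}, arXiv:1905.05712.

\end{thebibliography}

\end{document}
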